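\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Refresh}{\textsc{Refresh}}
\newcommand{\Light}{\textsc{LightPaths}}
\newcommand{\Raise}{\textsc{Raise}}

\title{Fully Dynamic Shortest Paths:\\ Near-Linear Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact distances in a weighted directed graph with $n$ vertices and $m$ edges that undergoes vertex insertions and deletions. Under the Online Matrix-Vector conjecture, maintaining even one distance takes $m^{1-o(1)}$ time per update, the cost of running Dijkstra's algorithm once.

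We show that every further distance costs only polylogarithmic time. For integer weights and no negative cycles, we maintain the distances of any $k$ vertex pairs in $\Ot(m+k)$ \emph{worst-case} update time.\footnote{Weights lie in $[-W,W]$, and $\Ot(\cdot)$ hides factors polynomial in $\log(nW)$. In statements about real weights it hides factors polynomial in $\log n$.} The previous bounds were $\Ot((m+k)n^{2/3})$ [Karczmarz, ICALP 2021] and $\Ot(n^{2.5})$ [Mao, STOC 2024]. For every $q\in[1,n]$ we also answer arbitrary distance queries in $\Ot(q)$ time with $\Ot(mn/q)$ worst-case update time. This improves on $\Ot(n^{4/5})$ query time with $\Ot(mn^{4/5})$ update time [Karczmarz and Sankowski, ICALP 2023], and it matches the amortized bounds of Roditty and Zwick for reachability. Our algorithms are Monte Carlo and work against an adaptive adversary. The main idea is to replace the hop limit of earlier data structures by a limit on ``tolls,'' which are vertex prices that grow exponentially with congestion.
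\end{abstract}

\section{Introduction}
A fully dynamic algorithm for All-Pairs Shortest Paths (APSP) gives access to the distances of a graph that keeps changing. Most work on the problem refreshes the whole distance matrix, and so spends at least $n^2$ time per update. On a sparse graph this is no faster than starting over. One would like the update time to depend only on the size of the graph and on the number of distances that are wanted. We show that it can be near-linear in their sum.

\paragraph{The Problem.}
We are given a weighted digraph $G$ on a set $V$ of $n$ vertices. It never has a negative cycle and never has more than $m$ edges, where $n\le m\le n^2$. A \emph{vertex update} of $v$ replaces the edges at $v$, and their weights, arbitrarily. This includes vertex insertions, vertex deletions and edge updates. We consider two kinds of output.
\begin{itemize}
\item A \emph{distance oracle} answers queries for the distance between any two vertices.
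\item In the \emph{multiple-pairs} problem there are at most $k$ \emph{tracked pairs}, whose distances are reported after every update. An update of $v$ may also change which pairs containing $v$ are tracked. The case $k=n^2$ is the classical dynamic APSP problem.
\end{itemize}
Time bounds must hold for every single operation, after an initial preprocessing. A randomized algorithm must give only correct answers with high probability, meaning probability $1-n^{-c}$ for any chosen constant $c$, on any sequence of polynomially many operations. An \emph{adaptive adversary} chooses each operation after seeing the distances reported so far.

\paragraph{Previous Work.}
Demetrescu and Italiano \cite{DI04} maintain the distance matrix in $\Ot(n^2)$ amortized time. For the worst case, Thorup \cite{Tho05} obtained $\Ot(n^{2.75})$ and Abraham, Chechik and Krinninger \cite{ACK17} obtained $\Ot(n^{2+2/3})$ with randomization. Probst Gutenberg and Wulff-Nilsen \cite{PW20} and Chechik and Zhang \cite{CZ23} improved the space and the deterministic bound. Mao \cite{Mao24} reached $\Ot(n^{2.5})$ with a Monte Carlo algorithm and argued that this is likely optimal.

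Less is known when $m$ is much smaller than $n^2$. For reachability, Roditty and Zwick obtained $O(m\sqrt n)$ amortized update time with $O(\sqrt n)$ query time \cite{RZ08}, and $O(m+n\log n)$ amortized update time with $O(n)$ query time \cite{RZ16}. Their oracle for unweighted distances has slower queries \cite{RZ11}. The first nontrivial oracle for sparse weighted digraphs is due to Karczmarz and Sankowski \cite{KS23}. The multiple-pairs problem was studied by Karczmarz \cite{Kar21} for a fixed set of pairs. Table~\ref{tab} lists the bounds.

\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|c|c|}
\hline
Update & Query or output & Weights & WC & Type & Reference\\
\hline
$\Ot(n^2)$ & all pairs & weighted & N & Det & \cite{DI04}\\
$\Ot(n^{2.5})$ & all pairs & weighted & Y & MC & \cite{Mao24}\\
$\Ot((m+k)n^{2/3})$ & $k$ pairs & real & Y & MC & \cite{Kar21}\\
$\Ot((m+k)n^{1/2})$ & $k$ pairs & real & Y & MC & \textbf{Theorem~\ref{thm:real}}\\
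$\Ot(m+k)$ & $k$ pairs & integer & Y & MC & \textbf{Theorem~\ref{thm:pairs}}\\
\hline
$O(m\sqrt n)$ & $O(\sqrt n)$ & reachability only & N & Det & \cite{RZ08}\\
$O(m+n\log n)$ & $O(n)$ & reachability only & N & Det & \cite{RZ16}\\
$\Ot(m\sqrt n)$ & $O(n^{3/4})$ & unweighted & N & MC & \cite{RZ11}\\
$\Ot(mn^{3/4})$ & $\Ot(n^{3/4})$ & unweighted & Y & Det & \cite{KS23}\\
$\Ot(mn^{4/5})$ & $\Ot(n^{4/5})$ & real & Y & Det & \cite{KS23}\\
$\Ot(mn^{2/3})$ & $\Ot(n^{2/3})$ & real & Y & MC & \textbf{Theorem~\ref{thm:real}}\\
$\Ot(mn/q)$ & $\Ot(q)$, any $q\in[1,n]$ & integer & Y & MC & \textbf{Theorem~\ref{thm:oracle}}\\
\hline
\end{tabular}
\caption{Fully dynamic algorithms for digraphs. ``WC'' marks worst-case bounds, ``Det'' means deterministic and ``MC'' means Monte Carlo.}\label{tab}
\end{table}

\paragraph{Our Results.}
In the first two theorems the weights are integers in $[-W,W]$.

\begin{theorem}\label{thm:pairs}
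There is a Monte Carlo data structure that maintains the exact distances of $k$ tracked pairs under vertex updates in $\Ot(m+k)$ worst-case update time, against an adaptive adversary. It uses $\Ot(n(m+k))$ preprocessing time and $\Ot(n^2+nk)$ space.
\end{theorem}

Under the Online Matrix-Vector (OMv) conjecture this update time is optimal up to subpolynomial factors, for all $m$ and $k$, even among amortized algorithms (Section~\ref{sec:current}). The theorem maintains all distances from $m/n$ sources, or the shortest cycle through every edge, in about the time of one run of Dijkstra's algorithm. At the extreme $k=n^2$ it gives $\Ot(n^2)$, so the conjectured $n^{2.5}$ barrier does not hold for polynomially bounded integer weights.

\begin{theorem}\label{thm:oracle}
For every $q\in[1,n]$ there is a Monte Carlo exact distance oracle with $\Ot(mn/q)$ worst-case time per vertex update and $\Ot(q)$ query time, against an adaptive adversary. It uses $\Ot(mn)$ preprocessing time and $\Ot(n^2)$ space.
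\end{theorem}

The choices $q=\sqrt n$ and $q=n$ give, up to logarithmic factors, the two reachability bounds of Roditty and Zwick, now for exact weighted distances and in the worst case. To our knowledge this worst-case trade-off was open even for reachability. The conference version of \cite{KS23} claimed it for edge updates and $q\le\sqrt m$, but the full version withdraws the claim and retains it only for acyclic graphs.

Integrality is used in one subroutine. With a slower substitute we still improve the known running times for real weights.

\begin{theorem}\label{thm:real}
For real weights there are Monte Carlo data structures, correct against an adaptive adversary, for the multiple-pairs problem with $\Ot((m+k)\sqrt n)$ worst-case update time, and for the oracle problem with $\Ot(mn^{2/3})$ worst-case update time and $\Ot(n^{2/3})$ query time.
\end{theorem}

We do not obtain near-linear update time for real weights or deterministically, and we prove no matching lower bound for Theorem~\ref{thm:oracle} when $q$ is polynomially smaller than $n$.

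\subsection*{Related Results}
\paragraph{Partially Dynamic Algorithms.}
If edges are only inserted or only deleted, $(1+\eps)$-approximate single-source distances in digraphs can be maintained in almost-linear total time \cite{Liu25,CLMW26}.

\paragraph{Algebraic Algorithms.}
Fast matrix multiplication gives subquadratic worst-case bounds under single-edge updates, for example for reachability \cite{San04} and approximate distances \cite{BN19}. These methods are aimed at dense graphs. Alman and Vassilevska Williams \cite{AV26} recently gave a truly subcubic algorithm for static APSP and refuted some hinted variants of OMv. Our optimality claim refers to the original conjecture, and our algorithms use no matrix multiplication.

\section{Techniques Overview}
\subsection{The Current Framework and a Lower Bound}\label{sec:current}
We first recall why $m+k$ is the right target. One update can change all $k$ reported values. For the term $m$, encode an $r\times r$ Boolean matrix $A$, with $r=\Theta(\sqrt m)$, by edges from row vertices to column vertices. Given Boolean vectors $x$ and $y$, one update joins a vertex $s$ to the rows in $x$, and another joins the columns in $y$ to a vertex $t$. Then $s$ reaches $t$ exactly when $x^\top Ay=1$. Under OMv, $r$ such products cannot be computed online in $O(r^{3-\eps})$ time, even after polynomial preprocessing \cite{HKNS15}.

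The worst-case algorithms of \cite{ACK17,PW20,Kar21,KS23,Mao24} precompute paths with at most $h$ edges, or hops. The \emph{congestion} of a vertex is the cost of repairing the stored paths through it. In the form given in \cite{PW20}, a vertex whose congestion passes a threshold is excluded from later paths. It becomes a \emph{center} of a lower layer, which is rebuilt more often and is responsible for the paths through its centers. In sparse graphs, a broken path is repaired by a local search whose cost is the degree of its endpoint \cite{Kar21,KS23}.

We keep these ideas. The framework loses polynomial factors in three places.
\begin{enumerate}
\item A path adds congestion to $h$ vertices, which multiplies the number of congested vertices by $h$. Yet a small $h$ needs a large hitting set for the longer paths.
\item Repairs are discarded. Each update pays again for all deletions since the last rebuild, because repaired paths obey no congestion bound.
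\item Hop-restricted paths are computed by the Bellman--Ford algorithm, in $O(mh)$ time.
\end{enumerate}
Mao's hop-dominant paths address the third loss in dense graphs. We remove all three.

\subsection{Replacing Hops by Tolls}
Every vertex has a toll, initially $1/n$, which doubles each time its congestion grows by about a fixed amount $\theta$. Call a path \emph{light} if its tolls sum to at most $1$. We sample each vertex as a \emph{hub} with probability about $\log n$ times its toll. A shortest path that is not light then contains a hub, and can be left to the layer below. So a stored path only has to be as short as the best light path.

Suppose that every path we store has toll $\Ot(1)$ when it is stored. Then storing paths of total repair cost $\Lambda$ raises the sum of all tolls by $\Ot(\Lambda/\theta)$, \emph{however many edges the paths have}. This bounds the number of hubs. A vertex is excluded after $O(\log n)$ doublings, so its congestion is $\Ot(\theta)$. Exponential prices are familiar from online routing \cite{AAP93}, and rounding them as they grow from online set cover \cite{AAABN09}. As in \cite{Mao24}, we estimate congestion by sampling, since we cannot afford to traverse all stored paths.

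\paragraph{Repairs That Can Be Kept.}
Each layer repairs the broken paths of all layers above it, under its own fresh tolls. A repaired path begins with an old path, and the old path may be expensive under the new tolls. In that case it contains a new hub. The old paths have low congestion, so few of them contain a new hub, and we can include their endpoints in the local search. We do not \emph{replace} these paths, since they are still valid. They therefore cause no new congestion and no further hubs. As a result congestion adds up over the layers instead of multiplying.

\paragraph{Light Paths in Near-Linear Time.}
We still have to find paths that are no longer than any light path and have toll $\Ot(1)$. This is a bicriteria form of the restricted shortest path problem \cite{Has92,ABK25}. We run Dijkstra's algorithm with a Lagrangian penalty on the toll, in the spirit of \cite{HZ80}, and let the multiplier grow geometrically with the toll already paid. It then suffices to keep $O(\log(nW))$ labels per vertex.

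\section{Preliminaries}
Let $G_a$ be the graph at \emph{time} $a$, that is, after $a$ updates. A \emph{walk} may repeat vertices and a \emph{path} may not. We write $w(P)$ for the weight of a walk and $V(P)$ for its vertex set. For a path $P$ through $v$, let $P[{\le}v]$ be its prefix ending at $v$. The symbol $\bot$ denotes a missing walk, with weight $\infty$ and no vertices. We use a word RAM with words of $\Theta(\log(nW))$ bits, and assume that $n$ exceeds a large constant. Put
\[
M:=n+2m+2k,\qquad U:=2nW,\qquad b:=\lceil c_0\log_2 n\rceil,
\]
where $c_0$ is a sufficiently large constant. For the oracle problem $k=0$.

\paragraph{The Adversary.}
Correct answers are determined by the input. Fix the adversary's coins and consider the operations it would issue against an algorithm that never errs. It issues the same operations against our algorithm up to our first failure. So it suffices to bound the failure probability on a \emph{fixed} sequence of polynomially many operations, and we assume such a sequence from now on.

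\subsection*{Ingredients}
We use a standard online form of the Chernoff bound.

\begin{lemma}\label{lem:chernoff}
A random process performs a bounded number of trials. Let $p_i$ be the probability that trial $i$ succeeds, conditioned on everything before it. Let $X$ be the number of successes and $\mu=\sum_ip_i$. With probability at least $1-2e^{-b}$, we have $X\le2\mu+2b$ and $\mu\le2X+2b$.
\end{lemma}
\begin{proof}
Let $X_i$ indicate the success of trial $i$. The conditional expectations of $2^{X_i}$ and $2^{-X_i}$ are $1+p_i\le e^{p_i}$ and $1-p_i/2\le e^{-p_i/2}$. Hence $2^Xe^{-\mu}$ and $2^{-X}e^{\mu/2}$ have expectation at most $1$. By Markov's inequality each exceeds $e^b$ with probability at most $e^{-b}$. Take logarithms.
\end{proof}

We apply this lemma polynomially many times, so with high probability all applications succeed. Negative weights are handled by Johnson's reweighting \cite{Joh77}.

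\begin{lemma}\label{lem:potential}
After $O(mn)$ preprocessing time, we can maintain in $\Ot(m)$ time per update a function $p:V\to[-nW,0]$ such that the \emph{reduced weight} $w(u,v)+p(u)-p(v)$ of every edge is a non-negative integer.
\end{lemma}
\begin{proof}
Let $p(u)$ be the least weight of a path ending at $u$, computed initially by Bellman--Ford. When $v$ is updated, the old function still lets us run Dijkstra's algorithm in $G-v$. One run, with all initial labels $0$, gives the corresponding function $p_0$ of $G-v$. The new value at $v$ is $p(v)=\min(0,\min_u(p_0(u)+w(u,v)))$. A second run with initial labels $\min(p_0(u),p(v)+w(v,u))$ gives the other values.
\end{proof}

Reduced weights preserve comparisons between walks with the same endpoints, also in the reversed graph. Every path has reduced weight at most $U$.

\section{A Layered Framework That Keeps Its Repairs}\label{sec:framework}
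This section derives Theorems~\ref{thm:pairs} and~\ref{thm:oracle} from one procedure, $\Refresh$, which is given in Section~\ref{sec:refresh}. Let $L:=\lfloor\log_2q\rfloor$, with $q=n$ for Theorem~\ref{thm:pairs}. Let $\Gamma=O(\log(nW))$ be the least integer with $\frac14(3/2)^\Gamma>U+\frac12$, and set
\[
\beta:=12b(\Gamma+1),\qquad \theta:=8\beta M\cdot n/2^L,\qquad \tau:=4b\theta(L+1).
\]
Note that $\theta\ge8\beta M$ and that $\theta$ and $\tau$ are $\Ot(Mn/q)$.

\subsection{States and Path Operations}\label{sec:states}
The \emph{snapshot} of time $a$ consists of $G_a$, its reduced weights, the tracked pairs, and the time of the last update of each vertex. Making a vertex $c$ a \emph{center} at time $a$ creates two \emph{tables}. The out-table $T$ has graph $G_T=G_a$, and the in-table has the reverse of $G_a$ as its graph. If a vertex is made a center several times, we regard these as different centers.

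A table $T$ of $c$ has one \emph{slot} $\pi_T[v]$ for each $v\in V$. The \emph{cost} $\kappa_T(v)$ of this slot is $1$ plus the number of edges and tracked pairs at $v$ in the snapshot of $T$. Costs never change, and the slots of a table cost at most $M$ in total. A vertex is \emph{alive} for $T$ at a given time if it has not been updated between the snapshot of $T$ and that time. A walk is alive if all its vertices are.

A \emph{state} of time $a$ is a collection of centers, made at times up to $a$, together with their tables. Each slot $\pi_T[v]$ holds either $\bot$ or a walk in $G_T$ from the center to $v$ that is alive at time $a$. Such a walk, reversed if $T$ is an in-table, exists in $G_a$ with the same weight. We need three more definitions.
\begin{itemize}
\item The \emph{congestion} of a vertex is the total cost of the slots whose walks visit it.
\item Let $P$ be a path in $G_T$ that starts at the center. The table $T$ \emph{covers} $P$ if $w(\pi_T[v])\le w(P[{\le}v])$ for all $v\in V(P)$.
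\item The \emph{candidate} of a center for a pair $(s,t)$ is $w(\pi_{T'}[s])+w(\pi_T[t])$, where $T'$ and $T$ are its in-table and out-table. It is never below the distance from $s$ to $t$ in $G_a$.
\end{itemize}
For every center and every pair tracked in its snapshot, the state keeps the candidate in one balanced search tree, ordered by pair and then by value. Writing a slot affects at most as many of these entries as the cost of the slot.

Each of our states results from at most $L+1$ calls to $\Refresh$, so it has at most $2n(L+1)$ tables. Section~\ref{sec:space} shows that the following operations are available, with worst-case bounds.
\begin{enumerate}
\item[(O1)] In $\Ot(1)$ time we can read the weight of a stored walk, store its extension by one edge, or assign it to a slot.
\item[(O2)] The vertices of a stored walk can be listed in $\Ot(n)$ time.
\item[(O3)] The slots whose walks visit a vertex of congestion $x$ can be listed in $\Ot(n+x)$ time.
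\item[(O4)] A writable copy of a finished state can be made in $\Ot(1)$ time.
\end{enumerate}

\subsection{The Refresh Lemma}
The call $\Refresh(S,a,D,C)$ receives a state $S$ of some time $a'\le a$, the set $D$ of vertices updated at times in $(a',a]$, and a set $C\subseteq V$. It returns a state $S'$ of time $a$ and a set $H\subseteq V$ of \emph{hubs}. The state $S'$ has the centers of $S$ and a new center for each vertex of $C$. A slot is \emph{open} if its table is new or its walk in $S$ visits $D$. Only open slots are written.

\begin{lemma}\label{lem:refresh}
Suppose that all congestions in $S$ are at most $\tau$, and let $\Lambda$ be the total cost of the open slots. Each of the following holds with high probability over the coins of the call.
\begin{enumerate}
\item[(a)] $|H|\le\beta(\Lambda/\theta+2b)$.
\item[(b)] The congestion of every vertex grows by at most $4b\theta$.
\item[(c)] The call takes $\Ot(\Lambda+(|D|+|H|+1)\tau)$ time.
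\item[(d)] Fix, before the call, a table $T$ and a path $P$ in $G_T$ that starts at its center and is alive at time $a$. Suppose that $T$ is new or covers $P$ in $S$. Then $P$ visits $H$, or $T$ covers $P$ in $S'$.
\end{enumerate}
\end{lemma}

\subsection{Algorithm Description}
For every layer $i\in[0,L]$ and every multiple $a\ge0$ of $2^i$, we compute a state $S_i(a)$ of time $a$ and a hub set $H_i(a)$.
\begin{itemize}
\item For $i=L$ they are the output of $\Refresh(\emptyset,a,\emptyset,V)$, where $\emptyset$ also denotes the empty state of time $a$.
\item For $i<L$, let $a'=\max\{0,\,2^{i+1}(\lfloor a/2^{i+1}\rfloor-1)\}$ and let $D$ be the set of vertices updated in $(a',a]$. They are the output of
\[
\Refresh\bigl(S_{i+1}(a'),\,a,\,D,\,D\cup H_{i+1}(a')\bigr).
\]
We call $S_{i+1}(a')$ the \emph{parent} of $S_i(a)$. Note that $|D|\le a-a'<2^{i+2}$.
\end{itemize}
The states of time $0$ are built during preprocessing, from layer $L$ down. The others are built in the background, as is usual for worst-case bounds \cite{Tho05,PW20}. During update $a$ we copy the snapshot in $O(M)$ time, and we spread the computation of $S_i(a)$ evenly over updates $a,\dots,a+2^i-1$. The parent is finished before update $a$, because $a'=0$ or $a'+2^{i+1}\le a$. A computation that exceeds the bound of Lemma~\ref{lem:layers} below is stopped and counts as a failure.

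In particular, $S_0(a)$ is finished within update $a$. We then run Dijkstra's algorithm in $G_a$ from and to every vertex of $H_0(a)$. The answer for a pair $(s,t)$ is the least of the following values.
\begin{enumerate}
\item For each $x\in H_0(a)$, the distance from $s$ to $x$ plus the distance from $x$ to $t$.
\item For an oracle query: the candidates in $S_0(a)$ of the center $s$ made in layer $L$, and of all centers made in lower layers.
\item For a tracked pair: the least candidate for $(s,t)$ in the search tree of $S_0(a)$.
\end{enumerate}

\subsection{Running Time Analysis}
\begin{lemma}\label{lem:layers}
Let $\alpha:=40b\beta(L+1)=\Ot(1)$. With high probability, for all $i$ and $a$, the congestions in $S_i(a)$ are at most $4b\theta(L+1-i)$, we have $|H_i(a)|\le\alpha2^i$, and computing $S_i(a)$ takes $\Ot(2^i\theta)$ time.
\end{lemma}
\begin{proof}
We use downward induction on $i$. The congestion bound follows from Lemma~\ref{lem:refresh}(b). It never exceeds $\tau$, so that lemma applies to every call.

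For $i=L$ we have $\Lambda\le2nM=2^L\theta/(4\beta)$. Part (a) gives $|H_L(a)|\le2^L/4+2b\beta\le\alpha2^L$.

For $i<L$, the open slots of old tables cost at most $|D|\tau$, and there are at most $|D|+\alpha2^{i+1}$ new centers. Thus
\[
\Lambda\le2^{i+2}\tau+2M\bigl(2^{i+2}+\alpha2^{i+1}\bigr).
\]
Since $2M\beta/\theta\le1/4$, part (a) gives
\[
|H_i(a)|\le16b\beta(L+1)2^i+2^i+\tfrac12\alpha2^i+2b\beta\le\alpha2^i.
\]
In both cases $\Lambda=\Ot(2^i\theta)$, and part (c) gives the time bound.
\end{proof}

Each layer therefore spends $\Ot(\theta)=\Ot(Mn/q)$ time per update. Since $|H_0(a)|=\Ot(1)$, the runs of Dijkstra's algorithm and the reporting of the tracked pairs take $\Ot(M)$ time. An oracle query examines $1+\sum_{i<L}(2^{i+2}+\alpha2^{i+1})=\Ot(q)$ centers and $\Ot(1)$ hubs. Preprocessing takes $\Ot(2^L\theta)=\Ot(nM)$ time. These are the time bounds of Theorems~\ref{thm:pairs} and~\ref{thm:oracle}.

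\subsection{Correctness}
\begin{lemma}\label{lem:correct}
With high probability every answer equals the true distance.
\end{lemma}
\begin{proof}
No answer is too small. Fix a time $a$, a pair $(s,t)$ at finite distance, and a shortest $s$-$t$ path $P$ in $G_a$, chosen without regard to our coins. Let $S_0=S_0(a)$, and let $S_{j+1}$ be the parent of $S_j$. Write $D_j$, $C_j$ and $H_j$ for the sets in the call that produced $S_j$. Then $C_L=V$, and $C_j=D_j\cup H_{j+1}$ for $j<L$.

A center $c$ on $P$ splits $P$ into two \emph{halves}: the part after $c$, which belongs to the out-table of $c$, and the reverse of the part before $c$, which belongs to the in-table. By a union bound, Lemma~\ref{lem:refresh}(d) holds in all $L+1$ calls for all tables and halves that meet its hypothesis.

If $P$ visits $H_0$, then item 1 gives the answer $w(P)$. Otherwise let $i$ be the lowest layer such that $P$ visits $C_i$. Choose a center $c\in C_i$ on $P$, taking $c=s$ if $i=L$. By the choice of $i$, the path $P$ avoids $D_0,\dots,D_{i-1}$ and $H_0,\dots,H_i$. Hence no vertex of $P$ was updated after the time of $S_i$. So both halves exist in the graphs of the tables of $c$, and they stay alive until time $a$. Applying Lemma~\ref{lem:refresh}(d) in layers $i,i-1,\dots,0$ in turn shows that the tables of $c$ cover them in $S_0$. The candidate of $c$ is therefore $w(P)$.

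An oracle query examines $c$ in item 2. If $(s,t)$ is tracked at time $a$, then it was tracked in the snapshot of $c$, because neither $s$ nor $t$ has been updated since. So item 3 includes this candidate.
\end{proof}

\section{Refreshing a State Using Tolls}\label{sec:refresh}
We now prove Lemma~\ref{lem:refresh}. Given tolls $z(v)\ge0$, we write $z(Y)$ for their sum over a set $Y$. For a walk $Q$, the sum $z(Q)$ counts each vertex as often as it is visited. We use the following subroutine, whose proof is in Section~\ref{sec:light}.

\begin{lemma}\label{lem:light}
Let $K$ be a directed multigraph with non-negative integer weights and a source $\sigma$. Let the tolls be multiples of $1/n$ in $[0,1]$, with $z(\sigma)=0$. A deterministic procedure $\Light(K,z)$ computes, in $\Ot(|V(K)|+|E(K)|)$ time, a prefix-closed set of \emph{kept} walks from $\sigma$ such that:
\begin{enumerate}
\item at most $\Gamma$ kept walks end at each vertex, and each kept walk has toll at most $\Gamma$;
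\item for every path $P$ from $\sigma$ with $z(P)\le1$ and $w(P)\le U$, some kept walk with the same endpoint has weight at most $w(P)$.
\end{enumerate}
\end{lemma}

\subsection{Algorithm Description}
Algorithm~\ref{alg:refresh} handles the tables one at a time, each in its own \emph{round}. Tolls start afresh in every call and only increase. Every increase may turn the vertex into a hub, and then the slots whose old walks visit it are \emph{flagged}. A flagged slot that is not open keeps its walk, but the current call does not build on that walk.

In the round of a table $T$ with center $c$, let $A$ be the set of vertices whose slots in $T$ are open or flagged. Let $A'$ consist of the vertices of $A$ that are alive for $T$ at time $a$ and have toll at most $1$. The \emph{local graph} $K_T$ has vertex set $A'\cup\{\sigma\}$ and the following edges:
\begin{itemize}
\item every edge of $G_T$ with both ends in $A'$;
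\item for every edge $(u,v)$ of $G_T$ with $u\notin A$, $v\in A'$ and $\pi_T[u]\ne\bot$, an edge $(\sigma,v)$ that stands for $\pi_T[u]$ followed by $(u,v)$;
\item if $c\in A'$, an edge $(\sigma,c)$ that stands for the walk consisting of $c$ alone.
\end{itemize}
The weight of an edge of $K_T$ is the reduced weight, in the snapshot of $T$, of what it stands for. A walk from $\sigma$ to $v$ in $K_T$ thus \emph{expands} to a walk from $c$ to $v$ in $G_T$ with that reduced weight. The expansion is alive at time $a$, because a slot outside $A$ is not open and so its walk avoids $D$. The graph $K_T$ has size $O(\sum_{v\in A}\kappa_T(v))$, and we build it by scanning the edges that enter $A$.

\begin{algorithm}[ht]
\caption{Refreshing a State}\label{alg:refresh}
\begin{algorithmic}[1]
\Procedure{Raise}{$v,\delta$}
  \State $z(v)\gets z(v)+\delta$
  \State Toss a coin that succeeds with probability $\min(1,3b\delta)$
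  \If{it succeeds and $v\notin H$}
    \State Add $v$ to $H$, and flag every slot whose walk in $S$ visits $v$
  \EndIf
\EndProcedure
\Function{Refresh}{$S,a,D,C$}
  \State $S'\gets$ a copy of $S$, with two new tables for each $c\in C$
  \State Open all new slots and all slots whose walks in $S$ visit $D$
  \State $H\gets\emptyset$, and $z(v)\gets0$ for all $v\in V$
  \For{$v\in V$}
    \State $\Raise(v,1/n)$
  \EndFor
  \For{each table $T$ with an open slot, in a fixed order}
    \State Build $K_T$ and run $\Light(K_T,z)$
    \For{each open slot $\pi_T[v]$ of $S'$}
      \State $\pi_T[v]\gets$ the expansion of a shortest kept walk to $v$, or $\bot$ if there is none
    \EndFor
    \State Pick at most one open slot of $T$, each $\pi_T[v]$ with probability $\kappa_T(v)/\theta$\label{line:pick}
    \For{each distinct vertex $u$ on the picked walk}
      \State $\Raise(u,z(u))$ \Comment{Double the toll}
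    \EndFor
  \EndFor
  \State \Return $S'$ and $H$
\EndFunction
\end{algorithmic}
\end{algorithm}

Line~\ref{line:pick} is well defined, since its probabilities sum to at most $M/\theta\le1$.

\subsection{Running Time Analysis}
The tolls depend on earlier coins. Nevertheless the hubs hit every fixed set that becomes expensive.

\begin{lemma}\label{lem:hit}
Fix a set $Y\subseteq V$ before the call, and fix either the start of a round or the end of the call. With high probability, if $z(Y)>1$ at that moment, then $Y\cap H\ne\emptyset$ at that moment.
\end{lemma}
\begin{proof}
Consider the coins tossed for vertices of $Y$ up to that moment, and suppose that $z(Y)>1$. If one of them had success probability $1$, we are done. Otherwise their probabilities sum to $\mu=3b\,z(Y)>3b$. By Lemma~\ref{lem:chernoff} the number of successes is at least $(\mu-2b)/2>0$.
\end{proof}

\begin{lemma}\label{lem:cheap}
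With high probability, every walk $Q$ written to a slot has $z(V(Q))\le\Gamma+1$ when it is written.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:hit} to the vertex set of every walk in $S$, at the start of the round of its table. An unflagged walk avoids $H$, so its vertex set has toll at most $1$. The walk $Q$ consists of at most one unflagged walk, followed by the vertices of one kept walk.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:refresh}(a)]
The probabilities on line~\ref{line:pick} sum to $\Lambda/\theta$ over all rounds. By Lemma~\ref{lem:chernoff}, the number $X$ of picks is at most $2\Lambda/\theta+2b$. The total toll is $1$ before the first round, and by Lemma~\ref{lem:cheap} each pick adds at most $\Gamma+1$. So the probabilities of all coins tossed by $\Raise$ sum to at most $3b(1+(\Gamma+1)X)$. Using Lemma~\ref{lem:chernoff} again,
\[
|H|\le6b\bigl(1+(\Gamma+1)X\bigr)+2b\le8b+\beta(\Lambda/\theta+b)\le\beta(\Lambda/\theta+2b).\qedhere
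\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:refresh}(b)]
Fix a vertex $v$, and suppose that $z(v)>1$ at the start of a round. Then $v$ is not in the local graph. The last increase of $z(v)$ exceeded $1/2$, so its coin succeeded with certainty, and all old walks through $v$ are flagged. Hence no walk written in this round visits $v$.

The toll of $v$ starts at $1/n$ and doubles whenever the picked walk visits $v$. By the previous paragraph, this happens at most $\log_2n+1\le b$ times. Regard each round as a trial that succeeds if the picked walk visits $v$. Its conditional success probability is the total cost of the slots that receive a walk through $v$ in this round, divided by $\theta$. By Lemma~\ref{lem:chernoff} these probabilities sum to at most $4b$. So the written walks add at most $4b\theta$ to the congestion of $v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:refresh}(c)]
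Recall that $n\le\theta\le\tau$. We apply (O3) to $S$ once for each vertex of $D$ and of $H$, in total time $\Ot((|D|+|H|)\tau)$. We group the listed slots by table, so tables without open slots are never visited. The flagged slots cost at most $|H|\tau$ in total. Each table has at most one round, so the local graphs have total size $O(\Lambda+|H|\tau)$.

By Lemma~\ref{lem:light}, the calls to $\Light$ take time near-linear in this size. The kept walks are prefix-closed, so storing their expansions takes one use of (O1) per kept walk. Writing the open slots and updating their candidates takes $\Ot(\Lambda)$ time. Initializing the tolls takes $\Ot(n)$ time. Finally, by (O2) each of the at most $2\Lambda/\theta+2b$ picks takes $\Ot(n)$ time, for a total of $\Ot(\Lambda+n)$.
\end{proof}

\subsection{Correctness}
\begin{proof}[Proof of Lemma~\ref{lem:refresh}(d)]
Suppose that $P$ avoids $H$. By Lemma~\ref{lem:hit} we have $z(P)\le1$ at the end of the call, and hence throughout the call. Let $v\in V(P)$. If the slot $\pi_T[v]$ is not open, then $T$ is not new and the slot is unchanged. Then $w(\pi_T[v])\le w(P[{\le}v])$ because $T$ covers $P$ in $S$.

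Now let the slot be open, and consider the round of $T$. Every vertex of $P$ is alive and has toll at most $1$, so $V(P)\cap A\subseteq A'$. If all of $P[{\le}v]$ lies in $A$, let $P'$ be the edge $(\sigma,c)$ of weight $0$ followed by $P[{\le}v]$.

Otherwise let $u$ be the last vertex of $P[{\le}v]$ outside $A$, and let $u'$ be its successor on $P$. In this case $T$ is not new, so $w(\pi_T[u])\le w(P[{\le}u])$. In particular $\pi_T[u]\ne\bot$. Let $P'$ be the edge $(\sigma,u')$ that stands for $\pi_T[u]$ and $(u,u')$, followed by the part of $P$ from $u'$ to $v$.

In both cases $P'$ is a path in $K_T$ with toll at most $1$. Its weight is at most the reduced weight of $P[{\le}v]$, which is at most $U$. By Lemma~\ref{lem:light}, some kept walk to $v$ is no longer than $P'$. Hence the walk written to $\pi_T[v]$ is no longer than $P[{\le}v]$.
\end{proof}

\subsection{Computing Light Paths}\label{sec:light}
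\begin{proof}[Proof of Lemma~\ref{lem:light}]
For integers $j\ge0$ let $\lambda_j:=\frac14(3/2)^j$, and define
\[
g(x):=\lambda_j\,(x-j+2)\qquad\text{for }x\in[j,j+1].
\]
The pieces agree at the integers because $3\lambda_j=2\lambda_{j+1}$. So $g$ is increasing and convex, with slope $\lambda_j$ on $[j,j+1]$, and $g(0)=1/2$. A walk $Q$ from $\sigma$ has \emph{class} $j(Q):=\lfloor z(Q)\rfloor$ and \emph{key} $\mathrm{key}(Q):=w(Q)+g(z(Q))$.

We maintain a priority queue that initially holds the trivial walk at $\sigma$. Repeatedly extract a walk $Q$ of least key. If a walk with the same endpoint and class has already been kept, discard $Q$. Otherwise keep $Q$, and insert each of its one-edge extensions whose class is less than $\Gamma$. Property 1 is immediate. Each edge is scanned at most $\Gamma$ times, and all keys are multiples of $1/(n2^{\Gamma+2})$. This gives the running time.

Extending a walk does not decrease its key, so keys are extracted in non-decreasing order. Consequently, for every inserted walk there is a kept walk with the same endpoint, the same class and no larger key.

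Let $P$ be as in property 2. Say that a walk $Q$ \emph{represents} a prefix $R$ of $P$ if they have the same endpoint and
\begin{equation}\label{eq:rep}
\mathrm{key}(Q)-\lambda_{j(Q)}\,z(R)\le w(R)+\tfrac12.
\end{equation}
We have $g(z(Q))\ge2\lambda_{j(Q)}$ and $z(R)\le1$, so \eqref{eq:rep} implies
\begin{equation}\label{eq:cons}
w(Q)+\lambda_{j(Q)}\le w(R)+\tfrac12.
\end{equation}
Since weights are integers, \eqref{eq:cons} gives $w(Q)\le w(R)$. Since $w(Q)\ge0$ and $w(R)\le U$, it also gives $j(Q)<\Gamma$. It remains to show that every prefix of $P$ is represented by a kept walk.

The trivial walk represents itself. Suppose that a kept walk $Q$ represents $R$. Let $e$ be the next edge of $P$, and let $\delta$ be the toll of its head. Let $Q'$ and $R'$ be the extensions of $Q$ and $R$ by $e$, and put $j=j(Q)$ and $j'=j(Q')\ge j$. By convexity, $g(z(Q)+\delta)\le g(z(Q))+\lambda_{j'}\delta$. Therefore
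\begin{align*}
\mathrm{key}(Q')-\lambda_{j'}z(R')
&\le\mathrm{key}(Q)+w(e)+\lambda_{j'}\delta-\lambda_{j'}\bigl(z(R)+\delta\bigr)\\
&\le\mathrm{key}(Q)-\lambda_jz(R)+w(e)\\
&\le w(R')+\tfrac12.
\end{align*}
So $Q'$ represents $R'$. In particular $j'<\Gamma$, and $Q'$ was inserted. The kept walk with the same endpoint and class has no larger key, so it satisfies \eqref{eq:rep} for $R'$ as well.
\end{proof}

\section{Space Efficiency and Real Weights}
\subsection{Space Efficiency}\label{sec:space}
We implement the operations of Section~\ref{sec:states} and bound the space. This completes the proofs of Theorems~\ref{thm:pairs} and~\ref{thm:oracle}.

\paragraph{Storing Walks.}
Each table stores its walks in a rooted tree whose root is the empty walk. Every other node records its last vertex, its weight and its parent, and a slot points to a node. An extension adds a leaf, and nodes are never removed. One call to $\Refresh$ adds at most $\Gamma$ nodes per vertex to a table. So a table has at most $\Gamma(L+1)=\Ot(1)$ nodes per vertex. In particular every walk has $\Ot(n)$ vertices, which gives (O2).

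We keep the Euler tour of each rooted tree in an AVL tree, and for each vertex we keep a list of its $\Ot(n)$ nodes in all tables. A new leaf adds two consecutive items to the tour, directly after the first item of its parent. We mark the nodes to which a slot currently points, and we count the marks in each AVL subtree. All of this takes $\Ot(1)$ time per operation, which gives (O1).

The slots whose walks visit $v$ correspond to the marked nodes in the subtrees of the nodes of $v$. Each such subtree is an interval of a tour, so its marks can be listed in $\Ot(1)$ time plus $\Ot(1)$ per mark. A slot is found $\Ot(1)$ times and has cost at least $1$. This gives (O3).

\paragraph{Storing States.}
A state has $\Ot(n)$ tables of size $\Ot(n)$, at most $L+1$ snapshots, and $\Ot(nk)$ candidates. View it as a memory image of $\Ot(n^2+nk)$ cells. For each state we store only the cells written since it was copied from its parent, in a balanced search tree indexed by address. To read a cell we search the state and then its at most $L$ ancestors. This gives (O4), and it slows every memory access by a factor of $\Ot(1)$. A parent is never modified.

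The state $S_i(a)$ is under construction, or in use for answers if $i=0$, only before update $a+2^i$. Its ancestor in layer $j\ge i$ has time at least $a-\sum_{l=i}^{j-1}2^{l+2}$. Hence a state of layer $j$ is no longer needed once $2^{j+2}$ updates have passed since its time. So each layer needs $O(1)$ memory blocks, which it reuses cyclically. The flags and local graphs of a running call take $\Ot(n^2)$ further space. The total is $\Ot(n^2+nk)$.

\paragraph{Reporting Paths.}
If we replace each weight $w$ by $nw+1$, all cycles become positive, and the original distances are recovered by dividing by $n$ and rounding down. A walk that attains a distance is then a simple shortest path. We can output it in $\Ot(1)$ time per edge by following parent pointers. The choice among tied paths may reveal our coins. So with path reporting, our guarantee holds against an oblivious adversary, and against an adaptive one if shortest paths are unique.

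\subsection{Real Weights}
\begin{proof}[Proof of Theorem~\ref{thm:real}]
Here weights are added, subtracted and compared at unit cost. Lemma~\ref{lem:potential} still gives non-negative reduced weights. Fix an integer $h\in[1,n]$. We replace $\Light$ by the usual rounding method \cite{Has92}.

Give each vertex $v\ne\sigma$ a size of $\lceil hz(v)\rceil$. This is at least $1$, since tolls in the local graph are positive. For every vertex and every total size up to $2h$, keep a shortest walk from $\sigma$ with that endpoint and that total size. Dynamic programming finds a prefix-closed set of such walks in $O(h)$ time per edge and vertex. Every kept walk has toll at most $2$. A path with toll at most $1$ and at most $h$ vertices besides $\sigma$ has total size at most $2h$, so some kept walk to its endpoint is no longer.

Run the data structure with this subroutine and $\Gamma=2$. The proofs of Lemma~\ref{lem:refresh}(a) and (b) are unchanged. Part (d) holds for paths $P$ with at most $h$ vertices, since the path $P'$ in its proof uses only $\sigma$ and vertices of $P$. A call now adds up to $2h$ nodes per vertex to a table, and a stored walk has at most $2h(L+1)$ vertices. So (O2) still holds, and the time bounds in (O3) and in part (c) grow by a factor of $O(h)$. The proof of Lemma~\ref{lem:correct} applies whenever the chosen shortest path has at most $h$ vertices.

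For longer paths we use a random hitting set \cite{UY91}. After each update, add every vertex to $H_0(a)$ independently with probability $\min(1,b/h)$. With high probability this adds $\Ot(n/h)$ vertices and hits every chosen shortest path with more than $h$ vertices. The update time is now
\[
\Ot\bigl(hMn/q+Mn/h\bigr),
\]
and the query time is $\Ot(q+n/h)$. For the multiple-pairs problem take $q=n$ and $h=\lceil\sqrt n\,\rceil$. For the oracle take $q=n^{2/3}$ and $h=\lceil n^{1/3}\rceil$.
\end{proof}

\end{document}
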